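\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathbf F}
\newcommand{\Fb}{\overline{\mathbf F}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\AGL}{\mathrm{AGL}}
\newcommand{\GammaL}{\mathrm{\Gamma L}}
\newcommand{\AGammaL}{\mathrm{A\Gamma L}}
\newcommand{\PGammaL}{\mathrm{P\Gamma L}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\rk}{\mathrm{rk}}

\begin{document}

\title[Conjugacy classes of affine primitive groups]{On the number of conjugacy classes of a primitive permutation group with abelian socle}
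\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a finite vector space and let $G\leq \GL(V)$ be irreducible. The non-coprime $k(GV)$ problem asks when the affine group $GV$ has more than $|V|$ conjugacy classes. We prove that, with finitely many exceptions, the only primitive linear groups with this property are the groups $\GL_d(q)$, $d\geq 2$, and that every irreducible example is induced from a module of bounded size or from a group containing $\GL_d(q)$. For all large primes $p$ we deduce the sharp bound $k(GV)\leq (p^2+p-1)^{(\dim V)/2}$ for completely reducible groups over $\F_p$.
\end{abstract}

\maketitle

\section{Introduction}

We write $k(X)$ for the number of conjugacy classes of a finite group $X$. A primitive permutation group with abelian socle is a semidirect product $GV$ of degree $n=|V|$, where $V$ is a finite vector space over $\F_p$ and $G\leq \GL(V)$ is irreducible. If $p$ does not divide $|G|$, the $k(GV)$ theorem says that $k(GV)\leq n$. In general this inequality can fail, and the \emph{non-coprime $k(GV)$ problem} of Guralnick--Tiep \cite[Problem 1.1]{GT} asks for the groups for which it does. Garzoni--Gill \cite{GG} treated the corresponding question for groups with nonabelian socle, and identified this problem as the missing step towards a description of all primitive groups with more classes than points.

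The aim of this paper is to solve the problem up to finitely many primitive linear groups and the groups induced from them. Earlier work is discussed in Subsection \ref{ss:context}.

A linear group is \emph{primitive} if it is irreducible and preserves no proper direct sum decomposition. Two families of linear groups on $\F_q^d$ will play a special role.

\begin{enumerate}
\item[(A)] The groups $H$ with $\SL_d(q)\leq H\leq \GammaL_d(q)$, where $d\geq 1$.
\item[(B)] The groups $H$ with $\GL_d(q)\leq H\leq \GammaL_d(q)$, where $d\geq 2$.
\end{enumerate}
Family (B) is a source of counterexamples, because
\begin{equation}\label{e:agl}
q^d<k(\AGL_d(q))<\frac{q}{q-1}\cdot q^d \qquad (d\geq 2);
\end{equation}
see \cite{FG2}, or Subsection \ref{ss:linear}. Our main result is that there is no other source of unbounded size. In all the statements of this introduction, $c$ denotes the same absolute constant.

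\begin{theorem}\label{t:main}
Let $GV$ be a primitive permutation group of degree $n$ with abelian socle $V$. Then one of the following holds.
\begin{enumerate}
\item $k(GV)\leq n$.
\item $GV\leq HW\wr S_r$ in product action on $n=|W|^r$ points, where $r\geq 1$, $H\leq \GL(W)$ is a primitive linear group, and either
\begin{itemize}
\item[(i)] $|W|\leq c$; or
\item[(ii)] $H$ belongs to \textup{(B)}, and $k(GV)\leq k(\AGL_d(q))^r$.
\end{itemize}
\end{enumerate}
\end{theorem}

Most of the work lies in the case of a primitive linear group, where the conclusion is stronger.

\begin{theorem}\label{t:primitive}
There is an absolute constant $\delta>0$ such that the following hold whenever $G\leq \GL(V)$ is primitive and $|V|>c$.
\begin{enumerate}
\item $k(GV)>|V|$ if and only if $G=\GL_d(q)$ and $V=\F_q^d$, with $d\geq 2$.
\item If $G$ does not belong to \textup{(A)}, then $k(GV)\leq |V|/\sqrt{|G|}+|V|^{1-\delta}$.
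\end{enumerate}
In particular, $k(GV)=O(|V|)$ for all primitive linear groups.
\end{theorem}

Theorem \ref{t:main} is a special case of a result on completely reducible groups. We call $V=W_1\oplus\cdots\oplus W_r$ a \emph{primitive decomposition} for $G\leq \GL(V)$ if $G$ permutes the summands and the stabilizer of each $W_i$ induces a primitive group on $W_i$. Every completely reducible group has one. Put
\[
\kappa_i=k(\AGL_d(q))
\]
if some subnormal subgroup of $G$ stabilizes $W_i$ and induces on it the group $\GL_d(q)$, with $d\geq 2$ and $|W_i|=q^d$. Otherwise put $\kappa_i=|W_i|$.

\begin{theorem}\label{t:general}
Let $V=W_1\oplus\cdots\oplus W_r$ be a primitive decomposition for $G\leq \GL(V)$, with $|W_i|>c$ for all $i$. Then $k(GV)\leq \kappa_1\cdots\kappa_r$. If $G$ permutes the summands nontrivially, then $k(GV)\leq \frac34\kappa_1\cdots\kappa_r$.
\end{theorem}

\begin{remark}
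(i) Every group in (B) is needed in Theorem \ref{t:main}. Write $H=\GL_d(q)\rtimes \Phi$, with $\Phi$ a group of field automorphisms, and let $G=\GL_d(q)^r\rtimes(\Phi\times C_r)$. Then $G$ is irreducible, the stabilizer of a summand induces $H$ on it, and $k(GV)\geq k(\AGL_d(q))^r/(r|\Phi|)$. By \eqref{e:agl}, this exceeds $|V|$ for large $r$.

(ii) Small exceptions exist: $k(GV)=10$ for $\SL_2(3)$ on $\F_3^2$, and $k(GV)=21$ for $\Sp_4(2)$ on $\F_2^4$. We do not compute $c$, and so we do not list the finitely many exceptions to Theorem \ref{t:primitive}.

(iii) The proofs depend on the classification of finite simple groups. They do not use the coprime $k(GV)$ theorem.
\end{remark}

\subsection{Two consequences}
In large characteristic there are no small summands, and we get a best possible bound.

\begin{corollary}\label{c:largep}
Let $p>c$ be prime, let $V=\F_p^a$, and let $G\leq \GL(V)$ be completely reducible.
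\begin{enumerate}
\item $k(GV)\leq (p^2+p-1)^{a/2}$. Equality holds if and only if $G=\GL_2(p)^{a/2}$, acting on the direct sum of the natural modules.
\item If $G$ has no composition factor $\PSL_d(p^f)$ with $d\geq 2$, then $k(GV)\leq |V|$.
\end{enumerate}
\end{corollary}

Combining Theorem \ref{t:main} with \cite[Theorem 1.1]{GG}, we obtain a statement for primitive groups with arbitrary socle.

\begin{corollary}\label{c:all}
Let $\Gamma$ be a primitive permutation group of degree $n$ with $k(\Gamma)>n$. Then $\Gamma\leq A\wr S_r$ in product action, where $r\geq 1$ and $A$ is a primitive group for which, up to permutation isomorphism, one of the following holds.
\begin{enumerate}
\item $A$ has degree at most $c$.
\item $A$ is $A_d$ or $S_d$, acting on the subsets of $\{1,\ldots,d\}$ of a given size.
\item $\PSL_d(q)\leq A\leq \PGammaL_d(q)$, acting on the $1$-subspaces of $\F_q^d$.
\item $\AGL_d(q)\leq A\leq \AGammaL_d(q)$ with $d\geq 2$, acting on $\F_q^d$.
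\end{enumerate}
\end{corollary}

\subsection{Context}\label{ss:context}
The coprime $k(GV)$ theorem, which is equivalent to Brauer's $k(B)$-conjecture for $p$-solvable groups, was proved for large $p$ by Robinson--Thompson \cite{RT} and completed in \cite{GMRS}. Corollary \ref{c:largep}(2) extends the large-prime case to all groups without the indicated composition factors.

Without coprimality, a polynomial bound for $k(GV)$ follows from Liebeck--Pyber \cite{LP}, and Mar\'oti \cite{Ma} gives $k(GV)\leq |V|^6$ for irreducible $G$. Linear bounds were known for particular classes of groups. Guralnick--Tiep \cite{GT} studied almost quasisimple groups. Guralnick--Mar\'oti \cite{GM} obtained explicit linear bounds in several further cases, and Fulman--Guralnick \cite{FG2} dealt with classical groups on their natural modules. For imprimitive groups, Keller \cite{Ke} proposed working with the classes of a normal subgroup that are fixed by a given element, and Hung--Mar\'oti--Mart\'inez Madrid \cite{HMM} treated full wreath products with semiprimitive top group. To our knowledge, no linear bound valid for all primitive linear groups has appeared before.

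Bounding $k(GV)$ in terms of $k(G)$ and fixed spaces is a standard method, used in \cite{GT,GM}, and Section \ref{s:general} follows Keller's strategy. Two further ingredients make the argument work in general. First, we deduce from the covering theorem of Liebeck--Shalev \cite{LSh} that at most $|G|^{1/4}$ elements of a primitive linear group have a very large fixed space (Lemma \ref{l:few}). A count of commuting pairs then reduces the problem to bounded dimension and to natural modules. Second, we prove a power saving for the number of classes fixed by an element that moves every summand (Lemma \ref{l:moved}).

Section \ref{s:primitive} is devoted to Theorem \ref{t:primitive}. The other results are proved in Section \ref{s:general}, and Section \ref{s:comments} contains two questions.

\section{Primitive linear groups}\label{s:primitive}

In this section we prove Theorem \ref{t:primitive}, in a form that also covers subnormal subgroups (Theorem \ref{t:technical}). Unless we say otherwise, implied constants are absolute, and $o(1)$ tends to $0$ as $|V|\to\infty$, uniformly in the groups involved.

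\subsection{Some preliminary results and notation}
We denote by $\cl(G)$ a set of representatives for the conjugacy classes of $G$. For $G\leq \GL(V)$ we set
\[
\tau(G)=\sum_{x\in \cl(G)}|C_V(x)|.
\]
The inequalities
\[
k(\Delta)/|\Gamma:\Delta|\leq k(\Gamma)\leq |\Gamma:\Delta|\,k(\Delta),\qquad k(\Gamma)\leq k(N)\,k(\Gamma/N),
\]
for $\Delta\leq \Gamma$ and $N\trianglelefteq \Gamma$, are from \cite{Ga} and will be used freely. So will the fact that an integer $t$ has at most $e^{3\sqrt t}$ partitions.

If $g$ normalizes $N$, let $k_g(N)$ be the number of classes of $N$ fixed by $g$. There are exactly $|N|k_g(N)$ commuting pairs in $gN\times N$. Hence $k_g(N)$ is also the number of $N$-orbits on the coset $gN$.

\begin{lemma}\label{l:fixed}
Let $N\trianglelefteq\Gamma$ and $g\in \Gamma$.
\begin{enumerate}
\item If $R\trianglelefteq N$ is normalized by $g$, then $k_g(N)\leq k(N/R)\max_{x\in gN}k_x(R)$.
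\item $k(\Gamma)\leq k(N)/|\Gamma:N|+2\sum k_x(N)$, where $xN$ runs over representatives for the nontrivial classes of $\Gamma/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $N/R$ has at most $k(N/R)$ orbits on $gN/R$. Every $N$-orbit lying above the orbit of $xR$ meets $xR$, and $R$ has $k_x(R)$ orbits on $xR$.

(2) At most $\sum k_x(N)$ classes lie outside $N$. By the orbit-counting lemma, at most $k(N)/|\Gamma:N|+\sum k_x(N)$ classes lie inside $N$.
\end{proof}

\begin{lemma}\label{l:pairs}
Let $G\leq \GL(V)$.
\begin{enumerate}
\item Let $N\trianglelefteq G$ and $g\in G$. Let $\varphi$ be a class function on $N$ such that $|V:[V,x]+[V,y]|\leq \varphi(y)$ whenever $x\in gN$ commutes with $y\in N$. Then $k_g(NV)\leq \sum\varphi(y)$, where $y$ runs over representatives for the classes of $N$ fixed by $g$.
\item For every normal subset $X$ of $G$,
\[
k(GV)\leq \frac{|X|^2}{|G|}|V|+2\sum_{x\in \cl(G)\setminus X}|C_V(x)|.
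\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $u,v\in V$, the elements $xu$ and $yv$ commute if and only if $xy=yx$ and $[u,y]=[v,x]$. The last equation has $|V|\cdot|V:[V,x]+[V,y]|$ solutions, so
\[
k_g(NV)=\frac1{|N|}\sum_{x\in gN}\ \sum_{y\in C_N(x)}|V:[V,x]+[V,y]|.
\]
An element $y\in N$ commutes with $|C_N(y)|$ elements of $gN$ if its class is fixed by $g$, and with none otherwise. This gives (1).

For (2), take $N=G$. The summand is at most $\min\{|C_V(x)|,|C_V(y)|\}$. Now sum separately over the pairs in $X\times X$, the pairs with $x\notin X$, and the pairs with $y\notin X$.
\end{proof}

If $x$ is semilinear but not linear on an $\F_q$-space $U$, then
\begin{equation}\label{e:semilinear}
|C_U(x)|\leq |U|^{1/2},
\end{equation}
because $C_U(x)\cap \lambda C_U(x)=0$ for any $\lambda\in\F_q$ moved by $x$.

We recall from \cite{FG1} that $k(\GL_j(q))\leq q^j$, and that the isometry group of a nondegenerate unitary, symplectic or quadratic form on $\F_q^j$ has $O(q^{j/2})$ classes. Moreover, a simple group of Lie type of untwisted rank $r$ over $\F_q$ has at most $100q^r$ classes.

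\begin{lemma}\label{l:classical}
Let $I$ be $\GL_u(q)$, or the isometry group of a nondegenerate unitary, symplectic or quadratic form on $\F_q^u$. Put $\theta=1$ in the first case and $\theta=1/2$ otherwise. At most $e^{O(\sqrt u)}q^{\theta j}$ classes of $I$ consist of elements whose generalized $1$-eigenspace has codimension $j$.
\end{lemma}

\begin{proof}
The space is the (orthogonal) direct sum of the generalized $1$-eigenspace and a canonical invariant complement. There are at most two isometry types for the complement, and $O(q^{\theta j})$ classes for the action on it. In every characteristic, a unipotent class is determined by its Jordan form together with a bounded number of choices for each of the at most $\sqrt{2u}$ distinct block sizes \cite{Wall,LSe}. So there are $e^{O(\sqrt u)}$ classes for the action on the generalized eigenspace.
\end{proof}

For the rest of this section, $H\leq \GL(V)$ is primitive. Every normal subgroup of $H$ is homogeneous on $V$, and so spans a simple $\F_p$-algebra. Fix a maximal abelian normal subgroup $Z$ of $H$, and let $F^*$ be the generalized Fitting subgroup of $C_H(Z)$. The centre of the algebra spanned by $F^*$ is a field $\F_q$, with $q=p^f$, normalized by $H$. Thus
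\[
V=\F_q^d,\qquad H\leq \GammaL_d(q),\qquad F^*\leq H_0:=H\cap \GL_d(q)\leq C_H(Z).
\]
The maximality of $Z$ gives $Z=H\cap\F_q^\times=Z(F^*)=C_{H_0}(F^*)$.

Write $F^*=FE$, where $F$ is the Fitting subgroup of $F^*$ and $E=L_1\cdots L_m$ is the product of the components of $H$. Put $S_i=L_i/Z(L_i)$. The $\F_q$-algebras spanned by $F,L_1,\ldots,L_m$ are semisimple, commute with each other, and generate an algebra with centre $\F_q$. Each of them is therefore a full matrix algebra over $\F_q$, and
\[
V=U_1\otimes\cdots\otimes U_m\otimes U',
\]
where $L_i$ acts on the factor $U_i$ only, and does so absolutely irreducibly. Put $u_i=\dim U_i\geq 2$. Then $u_1\cdots u_m\leq d$ and $m\leq \log_2d$.

\begin{lemma}\label{l:structure}
\begin{enumerate}
\item Every $y\in F\setminus Z$ is conjugate in $F$ to $zy$ for some $1\neq z\in Z$.
\item $|H:ZE|=|V|^{o(1)}$.
\item Let $M$ be the product of $Z$ and some of the $L_i$, and let $N$ be subnormal in $H$. Then $N\cap M$ is the product of $N\cap Z$ and the components of $M$ lying in $N$. Every class of $N\cap M$ is a class of $M$.
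\end{enumerate}
\end{lemma}

\begin{proof}
If $F$ had nilpotency class $t\geq 3$, then $\gamma_{t-1}(F)Z$ would be an abelian normal subgroup of $H$ properly containing $Z$. So $F'\leq Z=Z(F)$, which gives (1).

Representatives for the cosets of $Z$ in $F$ are eigenvectors, with distinct characters, for the conjugation action of $F$ on $d\times d$ matrices. Hence $|F:Z|\leq d^2$. Let $C$ be the kernel of the action of $H_0$ on $F^*/Z=F/Z\times S_1\times\cdots\times S_m$. Taking commutators embeds $C/Z$ in $\mathrm{Hom}(F^*/Z,Z)$, which has order at most $d^2$. Therefore
\[
|H:ZE|\leq f\cdot d^2\cdot|\Aut(F/Z)|\cdot m!\cdot\prod_i|\Out(S_i)|.
\]
Here $|\Aut(F/Z)|\leq d^{4\log_2d}$ and $|\Out(S_i)|=O(\log|S_i|)=O(d^2\log q)$. Since $m\leq\log_2d$, the logarithm of the right-hand side is $o(d\log q)$. This is (2).

For (3), recall that a component either lies in a given subnormal subgroup or centralizes it. The image of $N\cap M$ in $M/Z$ is a product of some of the $S_i$, and if $S_i$ occurs then $N$ does not centralize $L_i$. This proves the first assertion. The second follows, as $M$ is the product of $N\cap M$ and a subgroup centralizing it.
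\end{proof}

Consider now one component $L=L_i$, and drop the index from $S_i$, $U_i$ and $u_i$. We call $L$ \emph{generic} if it is an image of $\mathbf L^\sigma$, where $\mathbf L$ is a simply connected simple algebraic group over $\Fb$ and $\sigma$ is a Steinberg endomorphism. In that case, let $r$ be the rank of $\mathbf L$ and let $q_0=p^e$ be the size of the defining field, with the conventions $\SU_{r+1}(q_0)$, ${}^2B_2(q_0)$, and so on.

By Steinberg's theorems \cite{St}, $U\otimes\Fb$ is a tensor product, over $j\in\mathbf Z/e\mathbf Z$, of $j$-th Frobenius twists of restricted irreducible $\mathbf L$-modules. Let $J$ be the set of $j$ for which the factor is nontrivial. As $U$ is isomorphic to its $f$-th twist, we have $J+f=J$. Hence
\begin{equation}\label{e:field}
q_0\leq q^{|J|},\qquad\text{and } e\mid f \text{ if } |J|=1.
\end{equation}

We call $L$ \emph{natural} if it is $\SL_u(q_0)$, $\SU_u(q_0)$, $\Sp_u(q_0)$ or $\Omega^{\varepsilon}_u(q_0)$, and $U\otimes\Fb$ is a twist of the natural module or of its dual. In the unitary case, where $u\geq 3$, the $e$-th twist interchanges the natural module and its dual, so $2e\mid f$. Thus the natural module is always defined over a subfield $\F_{q_1}$ of $\F_q$, where $q_1=q_0^2$ for unitary groups and $q_1=q_0$ otherwise.

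\begin{lemma}\label{l:components}
We have $\log_qk(S)=O(u)$, and $\log_qk(S)=O(\sqrt u)$ unless $L$ is natural. If $L$ is not generic, then $|S|$ is bounded in terms of $u$.
\end{lemma}

\begin{proof}
With finitely many exceptions for $S$, a component that is not generic is of one of two kinds. Either $S=A_t$ with $t\leq u+2$, or $S$ is of Lie type, of rank $r$ over $\F_{q_0}$, in characteristic other than $p$. In the second case $q_0^r=u^{O(1)}$ by the Landazuri--Seitz bounds. (See \cite[\S 5.3]{KL} for both facts.) The assertions follow for these components.

If $L$ is generic, then $k(S)\leq 100q^{r|J|}$ by \eqref{e:field}, and $u\geq (r+1)^{|J|}$. If $|J|\geq 2$, then $r|J|\leq |J|u^{1/|J|}=O(\sqrt u)$, because $|J|\leq \log_2u$. If $|J|=1$, then $r<u$. Finally, a nontrivial restricted irreducible module for a classical group, other than the natural module and its dual, has dimension at least a constant times $r^2$ (see \cite[\S5.4]{KL} or \cite{Lu}). So if $|J|=1$, then $r=O(\sqrt u)$ unless $L$ is natural.
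\end{proof}

We can now state the result that will be proved in the rest of the section.

\begin{theorem}\label{t:technical}
There is an absolute constant $\delta>0$ such that the following hold for $|V|$ sufficiently large and every subnormal subgroup $N$ of $H$.
\begin{enumerate}
\item If $\SL_d(q)\nleq H$, then $k(NV)\leq |V|/\sqrt{|N|}+|V|^{1-\delta}$.
\item $k(NV)\leq |V|$, unless $d\geq 2$ and $N=\GL_d(q)$.
\item $H$ has a normal subgroup $M$, which is the product of $Z$ and some of the $L_i$, such that $|H:M|=|V|^{o(1)}$ and $\tau(M)\leq |V|^{5/3}$.
\end{enumerate}
\end{theorem}

\subsection{Elements with a large fixed space}
We will use the following theorem of Liebeck--Shalev \cite[Theorem 1.1]{LSh}.

\begin{theorem}\label{t:LS}
There is an absolute constant $c_0$ such that, if $S$ is a nonabelian finite simple group and $Y$ is a normal subset of $S$ with $|Y|>1$, then $Y^t=S$ for every integer $t\geq c_0\log|S|/\log|Y|$.
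\end{theorem}

\begin{lemma}\label{l:few}
There is an absolute constant $\eps\in(0,1/4)$ such that the set
\[
X=\{x\in H: |C_V(x)|>|V|^{1-\eps}\}
\]
satisfies $|X\cap N|\leq |N|^{1/4}$ for every subnormal subgroup $N$ of $H$.
\end{lemma}

\begin{proof}
Put $\eta=4(c_0+1)\eps$. Only finitely many simple groups $S$ satisfy $|\Out(S)|>|S|^{1/8}$. Choose $\eps$ so small that $\eta\leq 1/8$, and that $|S|^\eta<2$ for each of these groups.

By \eqref{e:semilinear}, every $x\in X$ lies in $H_0$, and it satisfies $\rk(x-1)<\eps d$. For $g\in \GL_d(q)$ put
\[
\nu(g)=\min_{\lambda\in\Fb}\rk(g-\lambda).
\]
The function $\nu$ is invariant under conjugation, inversion and multiplication by scalars, and $\nu(gh)\leq \nu(g)+\nu(h)$. In particular $\nu([a,x])<2\eps d$ for all $a\in H_0$ and $x\in X$. We also need the standard inequality
\begin{equation}\label{e:tensor}
\nu(ab)\geq \nu(a)\qquad\text{for } a\in L_i \text{ and } b\in C_{H_0}(L_i).
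\end{equation}
To see it, write $V=U_i\otimes W$, so that $b$ acts on $W$, and triangularize $b$ over $\Fb$. This gives a filtration of $V\otimes\Fb$ on whose factors $ab$ acts as scalar multiples of $a|_{U_i}$.

\textbf{The action on $F$.} By Lemma \ref{l:structure}(1), $\nu(y)\geq d/2$ for all $y\in F\setminus Z$. So if $x\in X$ and $a\in F$, then $[a,x]$ is a scalar. This scalar is $1$, because $\rk([a,x]-1)<d$. Thus $X$ centralizes $F$.

\textbf{The action on the components.} We may regard $\nu$ as a function on $S_i$. The group $S_i$ is generated by two elements. If both had $\nu<d/2$, their preimages would have a common eigenvector, and $L_i$ would fix a line in $V\otimes\Fb$. This is impossible, so $\nu(a)\geq d/2$ for some $a\in L_i$.

If some $x\in X$ did not normalize $L_i$, then $a^x$ would centralize $L_i$. Now \eqref{e:tensor} would give $d/2\leq \nu(a^{-1}a^x)<2\eps d$, which is false. So $X$ normalizes $L_i$. Let $X_i\subseteq\Aut(S_i)$ be the set of automorphisms induced by elements of $X$, and let
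\[
Y_i=\{s\in S_i:\nu(s)<2\eps d\}.
\]

Suppose that $Y_i=\{1\}$. The commutators $[b,x]$, with $b\in L_i$ and $x\in X$, have images in $Y_i$, so $X_i=\{1\}$.

Suppose instead that $|Y_i|>1$. By Theorem \ref{t:LS}, $Y_i^t=S_i$ for some $t\leq (c_0+1)\log|S_i|/\log|Y_i|$. Subadditivity gives $d/2<2\eps dt$, whence $2\leq |Y_i|\leq |S_i|^\eta$. By the choice of $\eps$, it follows that $|\Out(S_i)|\leq |S_i|^{1/8}$. If $x,x'\in X$ have the same image in $\Out(S_i)$, then $x^{-1}x'$ is the product of an element $b\in L_i$ and an element centralizing $L_i$. By \eqref{e:tensor}, the image of $b$ lies in $Y_i$. Hence $|X_i|\leq |\Out(S_i)||Y_i|$.

In both cases, $|X_i|\leq |S_i|^{1/4}$.

\textbf{Conclusion.} If $x,x'\in X$ induce the same automorphism on every $S_i$, then $x^{-1}x'\in C_{H_0}(F^*)=Z$. Since $\rk(x^{-1}x'-1)<d$, we get $x=x'$. As $N$ centralizes the components that it does not contain,
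\[
|X\cap N|\leq \prod_{L_i\leq N}|S_i|^{1/4}\leq |N|^{1/4}.\qedhere
\]
\end{proof}

We keep $\eps$ and $X$ from now on. By Lemmas \ref{l:pairs}(2) and \ref{l:few}, every subnormal subgroup $N$ of $H$ satisfies
\begin{equation}\label{e:key}
k(NV)\leq \frac{|V|}{\sqrt{|N|}}+2\sum_{x\in\cl(N)\setminus X}|C_V(x)|\leq \frac{|V|}{\sqrt{|N|}}+2k(N)|V|^{1-\eps}.
\end{equation}
This gives Theorem \ref{t:technical}(1) when $k(N)\leq |V|^{\eps/2}$. The next two subsections deal with groups having more classes than this.

\subsection{Large dimension}

\begin{lemma}\label{l:large}
There is an absolute constant $d_0$ such that the following holds if $d\geq d_0$ and $\SL_d(q)\nleq H$. We have $\tau(ZE)\leq |V|^{5/3}$, and every subnormal subgroup $N$ of $H$ satisfies
\[
k(N)\leq |V|^{\eps/2}\qquad\text{or}\qquad k(NV)\leq |V|^{1-\eps/5}.
\]
\end{lemma}

\begin{proof}
In this proof, $o(1)$ tends to $0$ as $d\to\infty$, uniformly in $q$. In particular $q=|V|^{o(1)}$. By Lemma \ref{l:structure},
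\begin{equation}\label{e:kN}
k(N)\leq |H:ZE|\cdot q\cdot\prod_{L_i\leq N}k(S_i)=|V|^{o(1)}\prod_{L_i\leq N}k(S_i).
\end{equation}
Let $C$ be an implied constant for both estimates in Lemma \ref{l:components}, and put $\beta=\eps/(4C)$.

\textbf{Assume first} that no natural component has $u_i>\beta d$. At most one $u_i$ exceeds $\sqrt d$, so
\[
\sum_i\log_qk(S_i)\leq \eps d/4+C\sqrt d\log_2d.
\]
For large $d$, \eqref{e:kN} gives $k(N)\leq |V|^{\eps/2}$ for every $N$. Taking $N=ZE$, we get $\tau(ZE)\leq |V|^{1+\eps/2}$.

\textbf{Assume now} that $L=L_1$ is natural and $u=u_1>\beta d$. Then $u_2\cdots u_m<1/\beta$. So $L$ is normal in $H$ for large $d$, and $\prod_{i\geq 2}k(S_i)=q^{O(1)}$. If $L\nleq N$, then $k(N)=|V|^{o(1)}$ by \eqref{e:kN}. If $L\leq N$, the same computation shows that $k(N/L)=|V|^{o(1)}$.

As an $\F_pL$-module, $V$ is a direct sum of $b$ copies of the natural module $U_0=\F_{q_1}^u$ (after applying an automorphism of $L$, if necessary). If $L=\SL_u(q_0)$ and $b=1$, then $q^d=q_1^u$. This forces $q=q_1$ and $d=u$, against our hypothesis. So in all cases $\theta\leq b/2$, where $\theta$ is attached as in Lemma \ref{l:classical} to the full linear or isometry group $I\geq L$.

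We have $|I:L|=O(q)$. By Lemma \ref{l:classical}, at most $|V|^{o(1)}q_1^{bs/2}$ classes of $L$ consist of elements $x$ for which $C_{U_0}(x)$ has codimension $s$. Such an element has $|C_V(x)|=|V|q_1^{-bs}$, and it lies outside $X$ if and only if $q_1^{bs}\geq |V|^\eps$. Summing over $s$, we obtain
\[
k(L)\leq |V|^{1/2+o(1)},\qquad \sum_{x\in \cl(L)\setminus X}|C_V(x)|\leq |V|^{1-\eps/2+o(1)}.
\]
The first estimate gives $\tau(ZE)\leq k(ZE)|V|\leq |V|^{3/2+o(1)}$.

Finally, suppose that $k(N)>|V|^{\eps/2}$. Then $L\leq N$, and $|L|\geq k(N)/k(N/L)\geq |V|^{\eps/2-o(1)}$. Applying the first inequality of \eqref{e:key} to $L$, we get
\[
k(NV)\leq k(N/L)\,k(LV)\leq |V|^{1-\eps/4+o(1)}.\qedhere
\]
\end{proof}

\subsection{Bounded dimension}
We fix $d_0$ as in Lemma \ref{l:large}.

\begin{lemma}\label{l:bounded}
Assume that $d<d_0$ and $\SL_d(q)\nleq H$. Let $M$ be the product of $Z$ and the generic components. Then $|H:M|=|V|^{o(1)}$, and
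\[
\sum_{1\neq x\in \cl(M)}|C_V(x)|=O(q^{-1/2}|V|).
\]
\end{lemma}

\begin{proof}
The bound on the index follows from Lemmas \ref{l:structure}(2) and \ref{l:components}. Note that $d\geq 2$, since $\SL_1(q)=1$. Let $L_1,\ldots,L_t$ be the generic components. It is enough to prove the following two claims.
\begin{itemize}
\item[(a)] The elements of $M$ with a given characteristic polynomial form $O(1)$ classes.
\item[(b)] For $1\leq s\leq d$, the elements $x\in M$ with $\rk(x-1)=s$ have $O(q^{s-1/2})$ distinct characteristic polynomials.
\end{itemize}

\textbf{Proof of (a).} Write $x=zx_1\cdots x_t$, where $z\in Z$ and $x_i$ is the image of $y_i\in\mathbf L_i^{\sigma_i}$. Since $\det x=z^d$, there are at most $d$ choices for $z$. The ratios of the eigenvalues of $x_i$ on $U_i$ are ratios of eigenvalues of $x$, and $x_i$ has determinant $1$ on $U_i$. This leaves $O(1)$ choices for the eigenvalues of $x_i$.

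The module $U_i\otimes\Fb$ extends to $\mathbf L_i$, and a maximal torus acts on it diagonally with kernel of order $O(1)$. So there are $O(1)$ choices for the $\mathbf L_i$-class of the semisimple part of $y_i$. As $\mathbf L_i$ is simply connected, the centralizer of this semisimple part is connected and reductive. By the Lang--Steinberg theorem, its $\mathbf L_i$-class determines its $\mathbf L_i^{\sigma_i}$-class. Finally, the number of unipotent classes of a finite reductive group is bounded in terms of the rank (see \cite{LSe}). This proves (a).

\textbf{Proof of (b).} Take one copy of $\mathbf L_i$ for each nontrivial factor in the Steinberg decomposition of $U_i$, and let $\mathbf M$ be the direct product of all these groups, for $1\leq i\leq t$. Let $\rho$ be the outer tensor product of the corresponding restricted modules. We may view $V\otimes\Fb$ as a sum of $b\geq 1$ copies of $\rho$, in such a way that $M$ is contained in the product of the scalars and the image of $\mathbf M$.

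Let $\mu_1,\ldots,\mu_d$ be the weights of $\mathbf M$ on $V\otimes\Fb$, with multiplicities. They lie in the convex hull of the Weyl group orbit of the highest weight. A restricted highest weight $\lambda$ of a module of dimension at most $d$ satisfies $\langle\lambda,\alpha^\vee\rangle<d$ for each simple root $\alpha$, as one sees by restricting to the corresponding $\SL_2$. So there are only $O(1)$ possibilities for the root system and the list $\mu_1,\ldots,\mu_d$, independently of $p$. By a \emph{relation} we mean a vector $(c_j)\in\mathbf Z^d$ with $\sum c_j=0$ and $\sum c_j\mu_j=0$.

\textbf{Assume first} that every index $j$ has $c_j\neq 0$ in some relation. Then there is a single relation with all $c_j\neq 0$, and we may take $c_j=O(1)$. The eigenvalues $\lambda_1,\ldots,\lambda_d$ of any $x\in M$, suitably ordered, satisfy $\prod\lambda_j^{c_j}=1$.

If $\rk(x-1)=s$, the characteristic polynomial of $x$ is $(T-1)^{d-s}g(T)$, with $g\in\F_q[T]$ monic of degree $s$. The roots $\alpha_1,\ldots,\alpha_s$ of $g$ satisfy $\prod_l\alpha_l^{c_{\pi(l)}}=1$ for some injection $\pi\colon\{1,\ldots,s\}\to\{1,\ldots,d\}$. After clearing denominators, this equation says that a difference of two distinct monomials vanishes. The product of these differences over all $\pi$ is a nonzero symmetric polynomial of degree $O(1)$. It is therefore a nonzero polynomial of degree $O(1)$ in the $s$ coefficients of $g$, and it has $O(q^{s-1})$ zeros in $\F_q^s$. So (b) holds in this case.

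\textbf{Assume now} that some index $j$ occurs in no relation. Then $\mu_j$ is not a convex combination of the other weights, so it is a vertex of their convex hull. The Weyl group is transitive on the vertices, and hence no relation involves a vertex. A weight that is not a vertex would be a convex combination of vertices, and would give such a relation. So all the weights are vertices, and they are affinely independent.

If $r_1,\ldots,r_l$ are the ranks of the simple factors of $\mathbf M$, it follows that
\[
b\prod_i(r_i+1)\leq d\leq 1+\sum_i r_i.
\]
Thus $b=l=1$ and $r_1=d-1$. So $\mathbf M=\SL_d$, and $\rho$ is the natural module or its dual. Therefore $M=ZL$, where $L$ is $\SL_d(q_0)$ or $\SU_d(q_0)$ and is natural. Since $\F_{q_1}\subseteq\F_q$ and $L\neq \SL_d(q)$, we have $q_0\leq q^{1/2}$.

Identify the characteristic polynomials of $\SL_d(\Fb)$ with the points of $\Fb^{\,d-1}$. After a linear change of coordinates, needed only in the unitary case, those of $L$ lie in $\F_{q_0}^{d-1}$. For $s=d$, this gives at most $q\cdot q_0^{d-1}\leq q^{d-1/2}$ polynomials, as required.

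Let $s<d$, and write $x=zy$ with $z\in Z$ and $y\in L$. Then $z^{-1}$ is an eigenvalue of $y$ of multiplicity at least $d-s$. The characteristic polynomials of $\SL_d(\Fb)$ having a root of multiplicity at least $d-s$ lie in a variety of dimension $s$ and degree $O(1)$. Such a variety contains $O(q_0^s)$ points of $\F_{q_0}^{d-1}$. For each of these points there are at most $d$ choices for $z$. As $q_0^s\leq q^{s-1/2}$, this completes the proof of (b).
\end{proof}

\subsection{Groups containing \texorpdfstring{$\SL_d(q)$}{SL(d,q)}}\label{ss:linear}
The groups between $\SL_d(q)$ and $\GL_d(q)$ are studied in more detail in \cite{FG2}. We include the short argument that we need.

Let $D\leq\F_q^\times$ have index $i$. Put $G_j=\{g\in\GL_j(q):\det g\in D\}$ and $\Gamma_j=G_j\F_q^j$. For $j\geq 2$, the group $G_j$ has two orbits on the irreducible characters of $\F_q^j$, with stabilizers isomorphic to $G_j$ and $\Gamma_{j-1}$. By Clifford theory,
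\begin{equation}\label{e:recursion}
k(\Gamma_d)=k(\Gamma_1)+\sum_{j=2}^dk(G_j),\qquad k(\Gamma_1)=|D|+\frac{q-1}{|D|}\leq q.
\end{equation}
For $j\geq2$ we have $q^j-q^{j-1}<k(\GL_j(q))\leq q^j$, the lower bound coming from the semisimple classes. So the case $i=1$ gives \eqref{e:agl}.

We will use several times that a class of $\GL_j(q)$ contained in $G_j$ splits into at most $|\GL_j(q):\F_q^\times\SL_j(q)|\leq j$ classes of $G_j$.

\begin{lemma}\label{l:linear}
Items \textup{(2)} and \textup{(3)} of Theorem \ref{t:technical} hold if $\SL_d(q)\leq H$.
\end{lemma}

\begin{proof}
For large $|V|$ we have $E=\SL_d(q)$. By Lemma \ref{l:classical},
\[
\tau(ZE)\leq d\sum_{j=0}^de^{O(\sqrt d)}q^j\cdot q^{d-j}=|V|^{1+o(1)}.
\]
So (3) holds with $M=ZE$.

For (2), put $N_0=N\cap\GL_d(q)$. The group $N$ either contains $E$ or centralizes it. So $N_0$ either consists of scalars or is one of the groups $G_d$.

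\textbf{Assume first} that $N=N_0$. If $N$ consists of scalars, then $k(NV)=|N|+(|V|-1)/|N|\leq |V|$. It remains to consider $N=G_d$ with $d\geq 2$ and $i\geq 2$; here $q\geq 3$. We claim that
\[
k(G_j)\leq q^j/i+j^2q^{j/2}.
\]
The quotient $\GL_j(q)/G_j$ is cyclic. So the number of $\GL_j(q)$-invariant classes of $G_j$ equals the number of invariant irreducible characters. Each of these characters has $i$ extensions, so this number is at most $q^j/i$.

If $x\in G_j$ has an elementary divisor $\phi^a$, with $\phi$ irreducible, then the determinants of the matrices commuting with $x$ include all $a$-th powers in $\F_q^\times$. Hence the class of $x$ can split only if these exponents $a$ have a common divisor $l\geq 2$. For a given $l$, such classes of $\GL_j(q)$ correspond to the classes of $\GL_{j/l}(q)$. So at most $jq^{j/2}$ classes split, and the claim follows. Now \eqref{e:recursion} gives
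\[
k(NV)\leq \frac{q}{2(q-1)}q^d+O(d^3q^{d/2})\leq \Big(\frac34+o(1)\Big)|V|.
\]

\textbf{Assume now} that $N\neq N_0$. Then $q\geq 4$, so $k(N_0V)\leq\frac43|V|$ by the previous case and \eqref{e:agl}. Let $g\in N\setminus N_0$, and let $\F_{q'}$ be the fixed field of $g$, so that $q'\leq q^{1/2}$.

Suppose that $x\in gN_0$ commutes with $y\in N_0$. Applying \eqref{e:semilinear} to the action of $x$ on $V/[V,y]$, we get $|V:[V,x]+[V,y]|\leq |C_V(y)|^{1/2}$. Moreover the invariant factors of $y$ have coefficients in $\F_{q'}$, so $y$ is conjugate in $\GL_d(q)$ to an element of $\GL_d(q')$. By Lemmas \ref{l:pairs}(1) and \ref{l:classical},
\[
k_g(N_0V)\leq d\sum_{j=0}^de^{O(\sqrt d)}q^{j/2}\cdot q^{(d-j)/2}=|V|^{1/2+o(1)}.
\]
Since $2\leq |N:N_0|\leq f$, Lemma \ref{l:fixed}(2) gives $k(NV)\leq \frac23|V|+|V|^{1/2+o(1)}$. This is less than $|V|$ for large $|V|$.
\end{proof}

\subsection{Proof of Theorems \ref{t:technical} and \ref{t:primitive}}
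By Lemma \ref{l:linear}, we may assume in Theorem \ref{t:technical} that $\SL_d(q)\nleq H$. Item (3) follows from Lemmas \ref{l:structure}(2), \ref{l:large} and \ref{l:bounded}. Item (2) is trivial for $N=1$, and follows from (1) for $N\neq 1$.

It remains to prove (1). By \eqref{e:key} and Lemma \ref{l:large}, we may assume that $k(N)>|V|^{\eps/2}$ and $d<d_0$. Let $M$ be as in Lemma \ref{l:bounded}, and put $N_1=N\cap M$. Then $|N:N_1|=|V|^{o(1)}$, so $|N_1|\geq |V|^{\eps/2-o(1)}$. By Lemma \ref{l:structure}(3), the classes of $N_1$ are classes of $M$. Applying Lemma \ref{l:pairs}(2) to $N_1$, with $\{1\}$ as the normal subset, we get
\[
k(NV)\leq |N:N_1|\,k(N_1V)\leq |V|^{1+o(1)}\big(|N_1|^{-1}+q^{-1/2}\big).
\]
Since $q>|V|^{1/d_0}$, item (1) holds with $\delta=\min\{\eps/5,1/(3d_0)\}$. This proves Theorem \ref{t:technical}.

Theorem \ref{t:primitive} is the case $N=H=G$, combined with \eqref{e:agl}.\qed

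\section{The general case}\label{s:general}

In this section we prove Theorem \ref{t:general} and deduce the remaining results. Let $V=W_1\oplus\cdots\oplus W_r$ be a primitive decomposition for $G$, with all $|W_i|$ sufficiently large. Let $H_i$ be the group induced on $W_i$ by its stabilizer.

For one index $i$ in each $G$-orbit, choose $Z_i\leq M_i\trianglelefteq H_i$ as in Theorem \ref{t:technical}(3). Define these subgroups for the other indices by conjugation in $G$. This is well defined, since both subgroups are normal in $H_i$.

For $I\subseteq\{1,\ldots,r\}$, put $V_I=\bigoplus_{i\in I}W_i$. We call a subgroup of $\GL(V_I)$ \emph{admissible} if it is induced by a subnormal subgroup of $G$ that stabilizes $V_I$. A normal subgroup of an admissible group is admissible, and so is the group that an admissible group induces on an invariant subspace $V_J$.

An admissible group on $W_i$ is subnormal in $H_i$. So, by Theorem \ref{t:technical}(2) and \eqref{e:agl},
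\begin{equation}\label{e:kappa}
\kappa_i=\max\{k(NW_i): N\leq\GL(W_i)\text{ admissible}\}\geq |W_i|.
\end{equation}
This number is constant on $G$-orbits.

We need two lemmas. The first concerns permutation groups.

\begin{lemma}\label{l:support}
Let $P$ be a primitive permutation group of degree $t$, and let $s\geq 2$. At most $e^{3s}$ classes of $P$ consist of elements moving exactly $s$ points.
\end{lemma}

\begin{proof}
If $P\geq A_t$, the number is at most twice the number of partitions of $s$. Otherwise, every nonidentity element of $P$ moves at least $2(\sqrt t-1)$ points, by Liebeck--Saxl \cite{LSa}. So we may assume that $\sqrt t\leq s$. By Mar\'oti \cite{Ma}, $k(P)$ is at most the number of partitions of $t$, which is at most $e^{3s}$.
\end{proof}

\begin{lemma}\label{l:moved}
Let $I$ be contained in a $G$-orbit, and let $w=|W_i|$ for $i\in I$. Let $D\leq\GL(V_I)$ be admissible, and let $h\in\GL(V_I)$ be the restriction of an element of $G$. Assume that $h$ normalizes $D$, and that no element of $hD$ stabilizes any $W_i$ with $i\in I$. Then
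\[
k_h(DV_I)\leq w^{6|I|/7}.
\]
\end{lemma}

\begin{proof}
Put $M_I=\prod_{i\in I}M_i$, $Z_I=\prod_{i\in I}Z_i$ and $D_0=D\cap M_I$. Both $D$ and $h$ normalize $D_0$. A permutation group of degree $|I|$ has at most $2^{|I|}$ classes \cite{LP}, and the kernel of the action of $D/D_0$ on $I$ embeds in $\prod H_i/M_i$. So $k(D/D_0)\leq w^{o(1)|I|}$, where $o(1)$ tends to $0$ as $w\to\infty$. By Lemma \ref{l:fixed}(1), it suffices to prove that
\begin{equation}\label{e:goal}
k_g(D_0V_I)\leq w^{(5/6+o(1))|I|}\qquad\text{for every } g\in hD.
\end{equation}

\textbf{We first claim} that a class of $M_I$ contains at most $d^{|I|}$ classes of $D_0$. Here $d\leq\log_2w$ is the dimension attached to $H_i$ in Section \ref{s:primitive}.

The group $M_I/Z_I$ is a direct product of nonabelian simple groups. The projection of $D_0$ to $M_i$ is subnormal in $H_i$, so the projection of $D_0Z_I/Z_I$ to each simple factor is trivial or surjective. By Scott's lemma \cite{Sc}, $D_0Z_I/Z_I$ is a direct product of full diagonal subgroups, supported on disjoint sets of simple factors. Two elements of such a subgroup that are conjugate in $M_I/Z_I$ are already conjugate in the subgroup.

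So if $y,y'\in D_0$ are conjugate in $M_I$, then $y'$ is conjugate in $D_0$ to $yz$ for some $z=(z_i)\in Z_I$. Comparing determinants on $W_i$ gives $z_i^d=1$ for all $i$. The claim follows.

\textbf{We now prove \eqref{e:goal}.} Choose a set $I_0$ containing one index from each cycle of $g$ on $I$. By hypothesis, $|I_0|\leq |I|/2$. Every $x\in gD_0$ permutes the summands in the same way as $g$, so $V_I=[V_I,x]+V_{I_0}$. Hence, for $y=(y_i)\in D_0$,
\[
|V_I:[V_I,x]+[V_I,y]|\leq \prod_{i\in I_0}|W_i:[W_i,y_i]|=\prod_{i\in I_0}|C_{W_i}(y_i)|.
\]
If the $D_0$-class of $y$ is fixed by $g$, then so is its $M_I$-class. The latter is then determined by the $M_i$-classes of the $y_i$ with $i\in I_0$. By the claim, Lemma \ref{l:pairs}(1) and Theorem \ref{t:technical}(3),
\[
k_g(D_0V_I)\leq d^{|I|}\prod_{i\in I_0}\tau(M_i)\leq d^{|I|}w^{5|I|/6}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:general}}
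We show by induction on $|I|$ that every admissible $B\leq \GL(V_I)$ satisfies
\[
k(BV_I)\leq \prod_{i\in I}\kappa_i,
\]
with an additional factor $3/4$ on the right if $B$ acts nontrivially on $I$. For $|I|=1$ this is \eqref{e:kappa}, so let $|I|\geq 2$.

\textbf{Assume first} that $B$ is intransitive on $I$. Let $J$ be an orbit of maximal size, put $J'=I\setminus J$, and let $B^J$ be the group induced on $V_J$. The subgroup $C_B(V_J)V_{J'}$ is normal in $BV_I$, with quotient $B^JV_J$, and $C_B(V_J)$ acts faithfully on $V_{J'}$. Thus
\begin{equation}\label{e:intransitive}
k(BV_I)\leq k(B^JV_J)\cdot k(C_B(V_J)V_{J'}).
\end{equation}
Both linear groups on the right are admissible, and the result follows by induction.

\textbf{Assume now} that $B$ is transitive on $I$. Write $w=|W_i|$ and $\kappa=\kappa_i\geq w$ for $i\in I$. Choose a system of at least two blocks in $I$, possibly singletons, on which $B$ acts primitively. Let $K$ be the kernel of this action and put $P=B/K$. By the intransitive case, $k(KV_I)\leq\kappa^{|I|}$.

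Let $g\in B\setminus K$ move exactly $s$ blocks. Let $J'$ be the union of these blocks, and put $J=I\setminus J'$ and $D=C_K(V_J)$. The subgroup $DV_{J'}$ is normal in $KV_I$ and is normalized by $g$. The quotient is $K^JV_J$, which has at most $\kappa^{|J|}$ classes by induction.

Since $V_J$ centralizes $DV_{J'}$, an element of $gKV_I$ acts on the classes of $DV_{J'}$ in the same way as some $h\in gK$. No element of $hD$ fixes an index in $J'$, because it moves every block in $J'$. Lemmas \ref{l:fixed}(1) and \ref{l:moved} now give
\[
k_g(KV_I)\leq \kappa^{|J|}w^{6|J'|/7}\leq \kappa^{|I|}w^{-s/7}.
\]
Finally, by Lemmas \ref{l:fixed}(2) and \ref{l:support},
\[
k(BV_I)\leq \kappa^{|I|}\Big(\frac1{|P|}+2\sum_{s\geq 2}e^{3s}w^{-s/7}\Big)\leq\frac34\kappa^{|I|},
\]
provided that $w$ is larger than an absolute constant. Taking $B=G$ completes the proof.\qed

\subsection{Proof of Theorem \ref{t:main} and of the corollaries}

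\begin{proof}[Proof of Theorem \ref{t:main}]
Take a primitive decomposition for $G$. As $G$ is irreducible, it is transitive on the summands. Hence $GV\leq HW\wr S_r$ in product action, where $H=H_1$ and $W=W_1$. Suppose that $|W|>c$ and $k(GV)>n$. By Theorem \ref{t:general}, we have $k(GV)\leq\kappa_1^r$, so $\kappa_1>|W|$. By \eqref{e:kappa} and Theorem \ref{t:technical}(2), $H$ belongs to (B) and $\kappa_1=k(\AGL_d(q))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:largep}]
We may assume that $c\geq 7$. All the summands of a primitive decomposition have size at least $p>c$, so Theorem \ref{t:general} applies. If $\kappa_i>|W_i|$, then a subnormal subgroup of $G$ maps onto $\GL_d(q)$ with $d\geq2$, and $\PSL_d(q)$ is a composition factor of $G$. This proves (2).

By \eqref{e:recursion}, $k(\AGL_2(p))=p^2+p-1$. Put $\gamma=(p^2+p-1)/p^2$ and $a_i=\dim_{\F_p}W_i$. If $\kappa_i>|W_i|$ and $a_i\geq 3$, then \eqref{e:agl} gives
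\[
\frac{\kappa_i}{|W_i|}<1+\frac1{p-1}<1+\frac{3(p-1)}{2p^2}\leq\gamma^{3/2}\leq \gamma^{a_i/2}.
\]
So in all cases $\kappa_i\leq (p^2+p-1)^{a_i/2}$, and equality forces $a_i=2$. This proves the inequality in (1).

If equality holds in (1), then every $a_i$ equals $2$, and $G$ stabilizes every $W_i$ by the last part of Theorem \ref{t:general}. Let $N_i$ be the group induced on $W_i$ by $C_G(W_1\oplus\cdots\oplus W_{i-1})$. Iterating \eqref{e:intransitive} gives $k(GV)\leq\prod k(N_iW_i)$. So $k(N_iW_i)=p^2+p-1$ for each $i$, and $N_i=\GL_2(p)$ by Theorem \ref{t:technical}(2). As $|G|=\prod|N_i|$, we get $G=\GL_2(p)^{a/2}$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:all}]
If the socle is abelian, Theorem \ref{t:main} gives (1) or (4). Suppose that the socle is nonabelian. Theorem 1.1 of \cite{GG} states that either $k(\Gamma)<n/2$, or $\Gamma\leq A\wr S_r$ in product action, where $A$ is as in (2) or (3) or belongs to an explicit finite list. We take $c$ to be larger than the degrees in that list.
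\end{proof}

\section{Further comments}\label{s:comments}

\subsection{Theorem \ref{t:main}(2)(i)}
Our value of $c$ depends on the constant in Theorem \ref{t:LS} and on the constants in Lemma \ref{l:bounded}, and we expect it to be far larger than necessary. Listing the small exceptions would require explicit estimates such as those of \cite{GT,GM}, and presumably extensive computation.

\begin{question}
Which primitive groups $G\leq\GL(V)$, other than the groups $\GL_d(q)$, satisfy $k(GV)>|V|$?
\end{question}

By Theorem \ref{t:primitive}, the answer is a finite list.

\subsection{Small characteristic}
The inequality in Corollary \ref{c:largep}(1) makes sense for every prime, and we know of no counterexample to it.

\begin{question}
Is $k(GV)\leq (p^2+p-1)^{a/2}$ for every prime $p$ and every completely reducible $G\leq \GL_a(p)$?
\end{question}

For $p=2$ there would be further cases of equality, since $k(\AGL_4(2))=25$. For $p\geq 7$, the proof of Corollary \ref{c:largep} shows that every primitive decomposition of a counterexample must have a summand of size at most $c$.

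\end{document}
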